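\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\Sw}{\mathcal S}
\newcommand{\Rg}{\mathcal R}
\newcommand{\bi}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[1]{\mathbb P\left[#1\right]}
\DeclareMathOperator{\EG}{EG}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\erfc}{erfc}

\title[The full edge process of random sorting networks]{Random sorting networks: the full edge process\\ and coalescing random walks}
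\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 60C05, 60K35}
\keywords{Sorting network, antisymmetric GUE, coalescing Brownian motions, nilCoxeter algebra}

\begin{document}

\begin{abstract}
We prove that the swaps near the edge of a uniformly random sorting network converge jointly to a stationary point process. This solves a problem of Gorin and Xu, who found the limit law of the first swap in a single row. The limit has two descriptions. It is the output of an infinite Edelman--Greene algorithm run on the eigenvalues of all corners of an antisymmetric GUE matrix. It is also the diffusive limit of an explicit multilevel system of coalescing random walks. In particular, the swaps in the first row converge to the Pfaffian point process of coalescing Brownian motions. Finally, at any diverging distance from the edge the local limit is the bulk one, so there are no other local limits.
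\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Put $N=\binom n2$. A \emph{sorting network} of size $n$ is a sequence $(s_1,\dots,s_N)$ such that the product of the adjacent transpositions $(s_t,s_t+1)$ is the reverse permutation $w_0\in\mathfrak S_n$. When $s_t=k$, we speak of a \emph{swap} in \emph{row} $k$ at time $t$. Stanley \cite{St} counted sorting networks, and Edelman and Greene \cite{EG} put them in bijection with standard Young tableaux of staircase shape. Throughout the paper the network is uniformly random. We extend it to all $t\in\Z$ by $s_{t+N}=n-s_t$, which makes it a stationary sequence \cite[Theorem 1]{AHRV}.

The probabilistic study of this object began with Angel, Holroyd, Romik and Vir\'ag \cite{AHRV}, whose conjectures on the global picture were proved by Dauvergne \cite{D}. The local picture is known in the bulk. Angel, Dauvergne, Holroyd and Vir\'ag \cite{ADHV} and Gorin and Rahman \cite{GR} showed that the swaps around row $\alpha n$, $0<\alpha<1$, converge jointly to a point process $S_{\rm local}$.

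Less is known at the edge. Rozinov \cite{R} found the limit laws of the first swap and of one spacing in row $1$. Gorin and Xu \cite{GX} did the same for every fixed row $k$. Their main theorem says that the time of the first swap in row $k$, multiplied by $2n^{-3/2}$, converges in law to the smallest positive eigenvalue of a $2k\times2k$ antisymmetric GUE (aGUE) matrix. They left open the joint law of several swaps, and pointed out the obstacle: the Edelman--Greene algorithm appears to need aGUE matrices of all sizes at once. In the bulk, the algorithm is local because some rows have no swaps in a given time window. At the edge the rate of swaps in row $k$ grows like $\sqrt k$, and this argument fails.

We construct the edge limit and identify it. The identification reveals a connection with coalescing particles which, as far as we know, has not been noticed before.

\subsection{Main results}
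Point processes are considered in the vague topology, and $\N=\{1,2,\dots\}$. Our object is the point process
$$\Sw_n=\bigl\{(s_t,\,2t\,n^{-3/2}):\ t\in\Z\bigr\}\subset\N\times\R .$$

\begin{definition}
A \emph{box} is an integer interval $[a,b]$ with $1\le a\le b$, and its \emph{level} is $a+b$. The staircase $\Delta_n$ consists of the boxes with $b\le n-1$. A \emph{tableau} on $\Delta_n$ is a function $T:\Delta_n\to(0,\infty]$ which is weakly increasing under inclusion and has distinct finite entries. We set $T=\infty$ outside $\Delta_n$.

One step of the \emph{Edelman--Greene algorithm} is as follows. The smallest entry $t$ lies in a box $[k,k]$. Record the point $(k,t)$ and erase this entry. As long as the empty box $[a,b]$ has a neighbor $[a-1,b]$ or $[a,b+1]$ with a finite entry, move the smaller of the two neighboring entries into the empty box. Then write $\infty$ in the empty box. We repeat this step until no finite entries remain, and let $\EG(T)$ be the set of recorded points.
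\end{definition}

\begin{definition}
Let $Y$ be an $\N\times\N$ matrix of independent standard Gaussians. The \emph{aGUE tableau} $\T$ assigns to $[a,b]$ the $a$th largest eigenvalue of the top-left $(a+b)\times(a+b)$ corner of $\frac{\sqrt{-1}}2(Y-Y^{T})$.
\end{definition}

The eigenvalues of consecutive corners interlace, so each restriction $\T|_{\Delta_R}$ is almost surely a tableau.

\begin{thm}[Edge limit]\label{thm:edge}
\leavevmode
\begin{enumerate}
\item[(a)] Almost surely, for all $K$ and $\tau$, the part of $\EG(\T|_{\Delta_R})$ in $[1,K]\times(0,\tau]$ is the same for all large $R$. Denote the limiting configuration by $\EG(\T)$.
\item[(b)] As $n\to\infty$, $\Sw_n$ converges in distribution to a point process $\Sw$ on $\N\times\R$. It is stationary in time, and its restriction to positive times has the law of $\EG(\T)$.
\end{enumerate}
\end{thm}

The first point of $\EG(\T)$ in row $k$ is $\T(k,k)$, so the theorem of Gorin and Xu describes one marginal of $\Sw$.

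Any one row of $\EG(\T)$ involves the whole infinite matrix. In our second description, the first $K$ rows evolve on their own.

\begin{definition}\label{def:system}
Consider the following particle system on the \emph{sites} $(x,m)\in\Z\times\N$ with $x+m$ even. Each particle belongs to a row $k\in\N$, and initially there are no particles. At each time $m=1,2,\dots$ we do the following.
\begin{enumerate}
\item Put a new particle of row $m$ at every site $(x,m)$.
\item Each particle of row $k$ looks at the particles of row $k-1$ that have just arrived at its site. If there are none (as is always the case for $k=1$), it jumps by $\pm1$ according to an independent fair coin. If there is one, it repeats the jump which that particle has just made. If there are two, one from each side, it splits into two particles, which jump by $+1$ and by $-1$.
\item Particles of the same row that arrive at the same site merge.
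\end{enumerate}
Let $\Xi_m$ be the set of points $\bigl(k,\frac{x}{2\sqrt m}\bigr)$ such that $(x,m)$ is occupied in row $k$.
\end{definition}

\begin{thm}[Coalescing walks]\label{thm:walks}
As $m\to\infty$, $\Xi_m$ converges in distribution to $\Sw$.
\end{thm}

Note that space for the particles corresponds to time for the network. Row $1$ consists of coalescing simple random walks, which leads to a closed formula. Write $\erfc(x)=\frac2{\sqrt\pi}\int_x^\infty e^{-y^2}dy$.

\begin{cor}[First row]\label{cor:row1}
Row $1$ of $\Sw$ has the law of the positions at time $1/4$ of standard coalescing Brownian motions started from every point of $\R$. That is, for $x_1<\dots<x_{2q}$,
\begin{multline}\label{eq:pf}
\lim_{n\to\infty}\pr{\Sw_n\text{ has no points in }\{1\}\times\bigl((x_1,x_2]\cup\dots\cup(x_{2q-1},x_{2q}]\bigr)}\\
=\Pf\bigl[\erfc(x_j-x_i)\bigr]_{1\le i<j\le 2q}.
\end{multline}
\end{cor}

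This process goes back to Arratia \cite{Ar}, and Tribe and Zaboronski \cite{TZ} showed that it is a Pfaffian point process. The case $q=1$ of \eqref{eq:pf} is Rozinov's first swap law. Differentiating the case $q=2$ shows that two consecutive spacings, seen from a typical point in row $1$ of $\Sw$, have the joint density
$$\tfrac4{\sqrt\pi}\,(x+y)\bigl(e^{-x^2-y^2}-e^{-(x+y)^2}\bigr),\qquad x,y>0 .$$
Its marginal is the spacing density $2xe^{-x^2}$ of \cite{R,GX}. For the other rows, Proposition \ref{prop:void} gives a convergent series for a family of probabilities that determines the law of $\Sw$.

Our last result covers the rows between the edge and the bulk.

\begin{thm}[All other rows]\label{thm:meso}
If $\min(k_n,n-k_n)\to\infty$, then
$$\Bigl\{\Bigl(s_t-k_n,\ \frac{4t\sqrt{k_n(n-k_n)}}{n^2}\Bigr):\ 1\le t\le N\Bigr\}$$
converges in distribution to the bulk process $S_{\rm local}$ of \cite[Theorem 1.2]{GR}.
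\end{thm}

For $k_n\sim\alpha n$ this is the theorem of \cite{ADHV,GR}. In view of the symmetry $k\mapsto n-k$, Theorems \ref{thm:edge} and \ref{thm:meso} describe the local limits along all sequences of rows.

\begin{remark}
Definition \ref{def:system} suggests a continuum version. Row $k$ should consist of coalescing Brownian motions which are reflected off row $k-1$, as in Warren's process \cite{W}, and are born in pairs at the coalescence points of row $k-1$. We do not prove this for $k\ge2$.
\end{remark}

\subsection{Methods}
\begin{itemize}
\item For Theorem \ref{thm:edge} we start from the convergence of random tableaux to $\T$, proved in \cite{GX}. We show that a perturbation of the tableau travels toward the edge at speed roughly $k$ at most when it is near row $k$. Since $\sum1/k=\infty$, it cannot arrive from infinity. The estimate uses the Markov growth of tableaux with hook-formula rates, a tool brought to this subject in \cite{ADHV}.
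\item For Theorem \ref{thm:walks} we work in the nilCoxeter algebra of Fomin and Stanley \cite{FS}. We expand certain void probabilities of the network and of the particle system in two series, and show that the series have the same limit term by term.
\item The particle system is a random realization of the Yang--Baxter moves behind the Cauchy identity for Schubert polynomials \cite{FS,FK}. The idea of turning commutation relations into Markov dynamics is known from domino shuffling \cite{EKLP} and from \cite{BF,BP}.
\item Theorem \ref{thm:meso} follows from a similar series for the tableau, combined with the local algorithm of \cite{GR}.
\end{itemize}

\section{Preliminaries}

\subsection{Tableaux and the Edelman--Greene bijection}
Placing $[a,b]$ in row $a$ and column $n-b$ identifies $\Delta_n$ with the Young diagram $(n-1,\dots,1)$. Our entries decrease along its rows and columns. An \emph{ideal} is a finite set of boxes closed under passing to subintervals. If $\mu\subset\Delta_n$ is an ideal, then $\Delta_n\setminus\mu$ is a Young diagram.

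The theorem of \cite{EG} states that the relation $\EG(T)=\{(s_t,t)\}_{t=1}^N$ is a bijection between tableaux $T$ on $\Delta_n$ with entries $1,\dots,N$ and sorting networks. We use four properties of the algorithm.
\begin{enumerate}
\item[(E1)] An entry that starts in $[a,b]$ is recorded in a row $k\in[a,b]$.
\item[(E2)] The entry of a given box never decreases. A step recorded in row $k$ changes only boxes containing $k$.
\item[(E3)] Replacing all entries larger than $\tau$ by $\infty$ does not change the output up to time $\tau$.
\item[(E4)] In the bijection, $s_t<s_{t+1}$ if and only if the entry $t+1$ of $T$ has a higher level than the entry $t$.
\end{enumerate}
The first three are immediate. For (E4), recall that jeu de taquin slides preserve descents \cite[Chapter 7, Appendix 1]{EC2}. When $t$ becomes the smallest entry, $t$ and $t+1$ occupy $[s_t,s_t]$ and $[s_{t+1},s_{t+1}]$.

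\subsection{Poissonization and the hook formula}
Let $\T_n$ be a uniformly random tableau on $\Delta_n$ with entries in $(0,L)$. We take $L=\sqrt n$ everywhere except in the proof of Theorem \ref{thm:meso}. Then $\EG(\T_n)=\{(s_t,\xi_t)\}_{t=1}^N$, where the network is uniform and $\xi_1<\dots<\xi_N$ are the order statistics of $N$ uniform points of $(0,L)$, independent of the network. If $L\to\infty$ and $L\le n$, the law of large numbers gives, for each fixed $C$,
\begin{equation}\label{eq:depois}
\max_{t\le Cn^2/L}\bigl|\xi_t-2Lt/n^2\bigr|\to0\quad\text{in probability.}
\end{equation}

\begin{thm}[{Gorin--Xu \cite[Section 3]{GX}}]\label{thm:GX}
For $L=\sqrt n$, the finite-dimensional distributions of $\T_n$ converge to those of $\T$.
\end{thm}

The finite-dimensional distributions of $\T$ are absolutely continuous \cite{FN}.

Let $\Hk(\lambda)$ be the product of the hook lengths of $\lambda$, so that $\lambda$ has $|\lambda|!/\Hk(\lambda)$ standard fillings. For an ideal $\mu$, and a box $v\notin\mu$ such that $\mu\cup v$ is an ideal, put
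$$w_n(\mu)=\frac{\Hk(\Delta_n)}{\Hk(\Delta_n\setminus\mu)},\qquad \rho_n(v\mid\mu)=\frac{w_n(\mu\cup v)}{w_n(\mu)} .$$
By the hook formula, $\sum_v\rho_n(v\mid\mu)=N-|\mu|$. Moreover, $\mu_t=\{v:\T_n(v)\le t\}$ is a Markov process which adds $v$ at rate $\rho_n(v\mid\mu_t)/(L-t)$.

Let $\alpha_j$ and $\beta_j$ be the numbers of boxes of $\mu$ with left and right endpoint $j$, respectively. Adding $v=[a,b]$ to $\mu$ shortens the hooks of the boxes $[j,b]$, $j<a$, and $[a,j]$, $j>b$. Hence
\begin{equation}\label{eq:rate}
\rho_n(v\mid\mu)=\prod_{j=1}^{a-1}\Bigl(1+\frac1{a+b-2j-\alpha_j}\Bigr)\prod_{j=b+1}^{n-1}\Bigl(1+\frac1{2j-a-b-\beta_j}\Bigr).
\end{equation}
No box of $\mu$ contains $v$, so $\alpha_j\le b-j$ and $\beta_j\le j-a$ in these products. Using $\frac1{X-\beta}=\frac1X+\frac\beta{X(X-\beta)}$, we see that their $j$th factors are at most
\begin{equation}\label{eq:factor}
\exp\Bigl(\frac1{2(a-j)}+\frac{\alpha_j}{2(a-j)^2}\Bigr)\quad\text{and}\quad\exp\Bigl(\frac1{2(j-b)}+\frac{\beta_j}{2(j-b)^2}\Bigr),
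\end{equation}
respectively.

\begin{lemma}\label{lem:hook}
\leavevmode
\begin{enumerate}
\item[(a)] If every box of $\mu$ has at most $\ell$ elements, then $\rho_n([a,b]\mid\mu)\le C_\ell\sqrt{a(n-b)}$.
\item[(b)] For each ideal $\mu$, the limit $w(\mu)=\lim_n n^{-|\mu|/2}w_n(\mu)$ exists.
\item[(c)] Let $\mu$ be an ideal of intervals of $\Z$, let $\mu+k_n$ be its shift, and let $\min(k_n,n-k_n)\to\infty$. Then $(k_n(n-k_n))^{-|\mu|/2}w_n(\mu+k_n)$ has a limit that depends only on $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{eq:factor}, because $\alpha_j,\beta_j\le\ell$. For (b) and (c), add the boxes of $\mu$ one at a time and use \eqref{eq:rate}. Only finitely many $\alpha_j,\beta_j$ are nonzero, and $J^{-1/2}\prod_{i=1}^J(1+\frac1{2i+c})$ converges as $J\to\infty$ for each $c\ge0$.
\end{proof}

Every $s_t$ has the law of $s_1$, and $\pr{s_1=k}=\rho_n([k,k]\mid\emptyset)/N$. Therefore, for $L=\sqrt n$,
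\begin{equation}\label{eq:mean}
\mathbb E\,\bigl|\EG(\T_n)\cap(\{k\}\times(0,\tau])\bigr|\le C\tau\sqrt k .
\end{equation}

\subsection{The nilCoxeter algebra}
This algebra has generators $u_1,\dots,u_{n-1}$ and relations
$$u_k^2=0,\qquad u_ku_{k+1}u_k=u_{k+1}u_ku_{k+1},\qquad u_ku_l=u_lu_k\ \text{ for }|k-l|>1 .$$
For a word $\bi=(i_1,\dots,i_d)$, the product $u_\bi=u_{i_1}\cdots u_{i_d}$ vanishes unless $\bi$ is a reduced word of a permutation $w$. In that case it equals a basis element $u_w$. Let $\tr Y$ be the coefficient of $u_{w_0}$ in $Y$. Then
\begin{equation}\label{eq:cyc}
\tr(u_kY)=\tr(Yu_{n-k}).
\end{equation}
Define
$$D_k=u_k+\dots+u_{n-1},\quad A_k(z)=(1+zu_{n-1})\cdots(1+zu_k),\quad B_k(z)=(1+zu_k)\cdots(1+zu_{n-1}).$$
Note that $B_k(z)=A_k(-z)^{-1}$. Fomin and Stanley \cite{FS} proved that $A_k(z)$ and $A_k(z')$ commute for all $z,z'$. So, for a fixed $k$, all three families commute with one another.

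We omit the argument when $z=1$ and the subscript when $k=1$. A superscript $(j)$ means that only the factors with letters at most $j$ are kept. Since $(1+u_j)^2=1+2u_j$, commutativity in the algebra generated by $u_1,\dots,u_j$ gives
\begin{equation}\label{eq:YB}
B_k^{(j-1)}\,(1+2u_j)\,A_k^{(j-1)}=A_k^{(j)}B_k^{(j)},\qquad k\le j .
\end{equation}

\section{The Edelman--Greene algorithm on aGUE eigenvalues}

\subsection{Statement of the result}

\begin{prop}\label{prop:local}
Fix $K$ and $\tau$. Almost surely, there are an integer $R$ and a neighborhood $O$ of $\T|_{\Delta_R}$ with the following property. For every $n\ge R$ and every tableau $T$ on $\Delta_n$ with $T|_{\Delta_R}\in O$, the configurations $\EG(T)$ and $\EG(T|_{\Delta_R})$ coincide in $[1,K]\times(0,\tau]$.
\end{prop}

In this section $\tau$ is fixed, and $\eps>0$ is an absolute constant chosen in Lemma \ref{lem:slow}. Let $p\ge4h$ be positive integers, and put $W=[p-2h,p+2h]$. We call the pair $(p,h)$ \emph{slow} for $T$ if
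\begin{enumerate}
\item[(i)] every box $[a,a+h]\subset W$ has an entry larger than $\tau$, and
\item[(ii)] no closed subinterval of $[0,\tau]$ of length at most $\eps/\sqrt p$ contains $h$ entries of boxes inside $W$.
\end{enumerate}
This is an open condition on finitely many entries.

\subsection{Propagation of a perturbation}

\begin{lemma}\label{lem:front}
Let two tableaux $T,T'$ coincide on $\Delta_R$. Suppose that finitely many pairs $(p_i,h_i)$ are slow for $T$, that $p_i\ge K$ and $p_i+2h_i<R$, that the intervals $(p_i,p_i+h_i]$ are disjoint, and that $\sum_i\eps/\sqrt{p_i}>\tau$. Then $\EG(T)$ and $\EG(T')$ coincide in $[1,K]\times(0,\tau]$.
\end{lemma}
\begin{proof}
By (E3) we may replace the entries larger than $\tau$ by $\infty$. Run the two algorithms in parallel, erasing the entry $t$ at time $t$. Define a \emph{front} $F$ which starts at $R-1$. It drops by $1$ whenever the algorithm for $T$ records a swap in a row $k\le F$ such that the initial entry $T(k,F)$ is finite.

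We claim that the two current tableaux always agree on the boxes with $b\le F$. By (E2), a step in a row $k>F$ does not change these boxes. A step in a row $k\le F$ occurs in both tableaux at once. While the empty box has $b<F$, both of its neighbors have $b\le F$, so it makes the same move in the two tableaux. Thus they still agree on $\{b\le F-1\}$ after the step. If $T(k,F)=\infty$, then by (E2) all boxes $[a,F]$ with $a\le k$ hold $\infty$ in both tableaux. These boxes do not change, so agreement on $\{b\le F\}$ persists. This proves the claim.

Now let $(p,h)$ be slow, and consider a drop from a position $F\in(p,p+h]$, caused by a swap $(k,t)$. Since $T(k,F)\le\tau$, condition (i) gives $k>F-h$, so $k\in(p-h,p+h]$. By (E1), the entry $t$ started in a box containing $k$. By (i), this box contains neither $[k-h,k]$ nor $[k,k+h]$, so it lies inside $W$. By (ii), the $h$ drops that take the front from $p+h$ to $p$ therefore span a time longer than $\eps/\sqrt p$.

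It follows that the front cannot cross all the intervals $(p_i,p_i+h_i]$ by time $\tau$. Hence $F>K$ throughout, and the two algorithms record the same swaps in rows $1,\dots,K$.
\end{proof}

\subsection{Most pairs are slow}

\begin{lemma}\label{lem:slow}
For a suitable $\eps>0$ and all $p\ge4h$, the probability that $(p,h)$ is not slow for $\T$ is at most $C_\tau\sqrt p/h$.
\end{lemma}
\begin{proof}
The boundary of this event lies in finitely many hyperplanes. By Theorem \ref{thm:GX} and absolute continuity, it suffices to prove the bound for $\T_n$ with $n$ large.

\textbf{Step 1.} For an ideal $\mu$ define
$$\Phi(\mu)=\sum_{[a,b]\in\mu}\bigl(h+\max(|a-p|,|b-p|)\bigr)^{-2}.$$
By (E1), the term of a box of $\mu_\tau$ is at most $(h+|k-p|)^{-2}$, where $k$ is the row in which its entry is recorded. Thus \eqref{eq:mean} gives
$$\mathbb E\,\Phi(\mu_\tau)\le C\tau\sum_{k\ge1}\frac{\sqrt p+\sqrt{|k-p|}}{(h+|k-p|)^2}\le C'\tau\,\frac{\sqrt p}h .$$
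So $\Phi(\mu_\tau)<1/18$ outside an event of probability at most $18C'\tau\sqrt p/h$. If (i) fails, then $\mu_\tau$ has at least $h^2/2$ boxes inside $W$, and each contributes at least $(3h)^{-2}$. Hence $\Phi(\mu_\tau)<1/18$ implies (i).

\textbf{Step 2.} Suppose that $\Phi(\mu)<1/18$. We bound the sum of $\rho_n(v\mid\mu)$ over $v=[a,b]\subset W$. Put $W'=[p-3h,p+3h]$, and split \eqref{eq:rate} into the factors with $j\in W'$ and the rest.

For $j\in W'$, the boxes counted by $\alpha_j$ and $\beta_j$ in \eqref{eq:rate} lie inside $W'$, because they do not contain $v$. So the first group of factors is exactly the quantity $\rho$ for the smaller staircase formed by the subintervals of $W'$. Its sum over $v$ is at most the number of boxes of that staircase, which is at most $28h^2$.

For $j>p+3h$ we have $j-b>h$ and $h+j-p\le4(j-b)$. A box of $\mu$ with right endpoint $j$ has its left endpoint larger than $a$, so it contributes $(h+j-p)^{-2}$ to $\Phi(\mu)$. The case $j<p-3h$ is symmetric. By \eqref{eq:factor}, the second group of factors is at most
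$$\exp\Bigl(\tfrac12\log\tfrac nh+\tfrac12\log\tfrac{2p}h+8\Phi(\mu)\Bigr)\le\frac{e\sqrt{2np}}h .$$
For large $n$ we have $L-\tau\ge\sqrt n/2$. Consequently, as long as $t\le\tau$ and $\Phi(\mu_t)<1/18$, boxes inside $W$ are added at a total rate of at most $C_0h\sqrt p$, where $C_0$ is an absolute constant.

\textbf{Step 3.} The process $\Phi(\mu_t)$ is increasing. By Step 2 there is a coupling with a Poisson process of intensity $C_0h\sqrt p$ which, on the event $\Phi(\mu_\tau)<1/18$, contains all entries up to $\tau$ of the boxes inside $W$. Every interval in (ii) lies in one of at most $1+\tau\sqrt p/\eps$ fixed intervals of length $2\eps/\sqrt p$. Such an interval contains $h$ or more Poisson points with probability at most $(2C_0\eps h)^h/h!\le(2eC_0\eps)^h$. Take $\eps=(2e^2C_0)^{-1}$. The resulting bound $(1+\tau\sqrt p/\eps)e^{-h}$ is at most $C_\tau\sqrt p/h$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
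Let $h_i=\lceil i\log i\rceil$ and $p_i=\sum_{j<i}h_j\sim\frac12i^2\log i$. We keep only those $i$ for which $p_i\ge\max(K,4h_i)$. The intervals $(p_i,p_i+h_i]$ are disjoint, $\sqrt{p_i}/h_i\to0$, and $\sum_ip_i^{-1/2}=\infty$.

By Lemma \ref{lem:slow}, the pairs that are not slow for $\T$ contribute to $\sum_{i\le I}p_i^{-1/2}$ an expected fraction which tends to $0$ as $I\to\infty$. So the sum over the slow pairs with $i\le I$ tends to infinity in probability. Being monotone in $I$, it does so almost surely.

Choose finitely many slow pairs with $\sum\eps/\sqrt{p_i}>\tau$, and choose $R$ larger than all the corresponding $p_i+2h_i$. These pairs remain slow in a neighborhood $O$ of $\T|_{\Delta_R}$. Now apply Lemma \ref{lem:front} with $T'=T|_{\Delta_R}$. \qed

\section{Void probabilities}

\subsection{Statement of the result}
Let $k_0,\dots,k_q$ be positive integers with $k_0=k_q=1$ and $|k_i-k_{i-1}|=1$. Let $0\le x_1\le\dots\le x_q$. These data define a \emph{region}
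$$\Rg=\bigcup_{i=1}^{q-1}\{k\in\N:k<k_i\}\times(x_i,x_{i+1}] .$$
Every finite union of sets $[1,K]\times(x,y]$ with $x\ge0$ is a region.

Define linear maps on the nilCoxeter algebra, and their iterates on $1$, by
$$\partial_iY=D_{k_{i-1}}Y-YD_{k_i},\qquad \theta_{i,j}=\partial_i^{\,j}1 .$$
We show below that $\theta_{i,j}$ does not depend on $n$ once $n$ is large.

For a word $\bi$ of length $d$, let $c(\bi,\mu)$ be the number of tableaux with entries $1,\dots,d$ on the ideal $\mu$, and $\infty$ elsewhere, whose output is $\{(i_t,t)\}_{t=1}^d$. With $w(\mu)$ from Lemma \ref{lem:hook}, put
$$\phi(u_\bi)=\sum_\mu c(\bi,\mu)\,w(\mu),$$
and extend $\phi$ linearly. By Lemma \ref{lem:phi} below, this is consistent with the relations of the algebra.

\begin{prop}\label{prop:void}
The series
\begin{equation}\label{eq:G}
G(\Rg)=\sum_{j_1,\dots,j_q\ge0}\frac{x_1^{j_1}\cdots x_q^{j_q}}{j_1!\cdots j_q!}\;\phi(\theta_{1,j_1}\cdots\theta_{q,j_q})
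\end{equation}
defines an entire function of $x_1,\dots,x_q$, and
$$\lim_{n\to\infty}\pr{\EG(\T_n)\cap\Rg=\emptyset}=G(\Rg)=\lim_{m\to\infty}\pr{\Xi_m\cap\Rg=\emptyset}.$$
\end{prop}

\subsection{Two functionals}
With $L=\sqrt n$, set
$$\phi_n(Y)=\frac{\tr(Ye^{LD})}{\tr e^{LD}},\qquad \widetilde\phi_n(Y)=\frac{\tr(YB^n)}{\tr B^n}.$$

\begin{lemma}\label{lem:phi}
Let $\bi$ be a word of length $d$.
\begin{enumerate}
\item[(a)] Both $\phi_n(u_\bi)$ and $(2\sqrt n)^d\,\widetilde\phi_n(u_\bi)$ converge to $\phi(u_\bi)$.
\item[(b)] If all letters of $\bi$ are at most $R$ and each occurs at most $s$ times, then $0\le\phi_n(u_\bi)\le(C_s\sqrt R)^d$.
\item[(c)] If all letters of $\bi$ are at most $n/2$, then $0\le\widetilde\phi_n(u_\bi)\le n^{-d/2}\phi_n(u_\bi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number $\tr(u_\bi D^{N-d})$ counts the sorting networks that begin with $\bi$. By the bijection, (E3) and the hook formula,
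\begin{equation}\label{eq:phi1}
\phi_n(u_\bi)=n^{-d/2}\sum_\mu c(\bi,\mu)\,w_n(\mu).
\end{equation}

Next, $\tr(u_\bi B^n)$ counts the same networks together with a sequence $1\le f_{d+1}\le\dots\le f_N\le n$ such that $f_t<f_{t+1}$ whenever $s_t>s_{t+1}$. Replace each entry $t>d$ of the tableau by $n+1-f_t$. By (E4), this is the inverse of the usual standardization. It produces every semistandard filling of the Young diagram $\Delta_n\setminus\mu$ with entries at most $n$ exactly once. The box $[a,b]$ has content $n-a-b$, so the hook-content formula \cite[Corollary 7.21.4]{EC2} gives
\begin{equation}\label{eq:phi2}
\widetilde\phi_n(u_\bi)=\sum_\mu c(\bi,\mu)\,w_n(\mu)\prod_{[a,b]\in\mu}\frac1{2n-a-b}.
\end{equation}

Suppose that $c(\bi,\mu)>0$ and $[a,b]\in\mu$. Then $[b,b]\in\mu$, so $b$ is a letter of $\bi$ by (E1). Thus both sums run over a finite set of ideals which is independent of $n$. Parts (a) and (c) now follow from \eqref{eq:phi1}, \eqref{eq:phi2} and Lemma \ref{lem:hook}(b).

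For (b), let a box of $\mu$ have $\ell$ elements. The entries of its $\ell(\ell+1)/2$ sub-boxes are recorded in $\ell$ rows. Hence $\ell(\ell+1)/2\le s\ell$, and so $\ell\le2s$. Lemma \ref{lem:hook}(a) gives $w_n(\mu)\le(C_s\sqrt{Rn})^d$. Moreover, the entry $t$ lies in a box which contains $i_t$ and has at most $2s$ elements. Therefore $\sum_\mu c(\bi,\mu)\le(2s)^{2d}$, and (b) follows.
\end{proof}

\subsection{The steps of a region}
The next lemma is the main algebraic fact. It shows that moving $A$ or $B$ across a step of the region acts as a polynomial of degree one in $\partial_i$.

\begin{lemma}\label{lem:theta}
Write $k=k_{i-1}$, $k'=k_i$, $l=\min(k,k')$ and $\partial=\partial_i$.
\begin{enumerate}
\item[(a)] For every $Y$ in the span of the elements $\theta_{i,j}$, $j\ge0$,
\begin{equation}\label{eq:cross}
Y\,A_{k'}=A_k\cdot\bigl((1-\partial)Y\bigr),\qquad B_k\,Y=\bigl((1+\partial)Y\bigr)\cdot B_{k'} .
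\end{equation}
\item[(b)] The element $\theta_{i,j}$ is a signed sum of at most $3^j$ words of length $j$. Their letters lie in $[l,l+j-1]$, and each letter occurs at most twice in each word. The sum does not depend on $n$ for $n\ge l+j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the map $\Gamma_zY=A_k(z)^{-1}YA_{k'}(z)$. It commutes with $\partial$, because $D_k$ commutes with $A_k(z)$ and $D_{k'}$ commutes with $A_{k'}(z)$. We have $A_l(z)=A_{l+1}(z)(1+zu_l)$. Also $\partial1=u_l$ if $k=l$, and $\partial1=-u_l$ if $k=l+1$. In both cases $\Gamma_z1=(1-z\partial)1$. Hence $\Gamma_z=1-z\partial$ on the span of the $\theta_{i,j}$. Taking $z=1$ and $z=-1$ gives (a).

Since $\partial$ is nilpotent, we also obtain
$$\sum_{j\ge0}z^j\theta_{i,j}=\Gamma_z^{-1}1=A_k(z)A_{k'}(z)^{-1}=1\pm z\,A_{l+1}(z)\,u_l\,A_{l+1}(z)^{-1}.$$
Conjugate $u_l$ successively by $1+zu_{l+1}$, $1+zu_{l+2}$, and so on. Conjugation by $1+zu_a$ fixes a word whose letters are all smaller than $a-1$. It turns a word $Y$ with largest letter $a-1$ into
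$$Y+zu_aY-zYu_a-z^2u_aYu_a .$$
So every word is built from $u_l$ by repeatedly attaching the next letter on the left, on the right, or on both sides. The number $n_j$ of words of length $j$ satisfies $n_j\le2n_{j-1}+n_{j-2}$ for $j\ge2$, and (b) follows.
\end{proof}

Suppose that $j_1+\dots+j_q=d$. Then $\theta_{1,j_1}\cdots\theta_{q,j_q}$ is a signed sum of at most $3^d$ words, whose letters are at most $q+d$ and occur at most $2q$ times each. By Lemma \ref{lem:phi}(b), uniformly in $n$,
\begin{equation}\label{eq:dom}
|\phi_n(\theta_{1,j_1}\cdots\theta_{q,j_q})|\le\bigl(C_q\sqrt{q+d}\,\bigr)^d .
\end{equation}
If all these letters are at most $n/2$, then Lemma \ref{lem:phi}(c) gives the same bound for $n^{d/2}\widetilde\phi_n$. Finally, for every $X>0$,
\begin{equation}\label{eq:sum}
\sum_{j_1,\dots,j_q\ge0}\frac{X^{d}\,(C_q\sqrt{q+d})^d}{j_1!\cdots j_q!}=\sum_{d\ge0}\frac{(qXC_q\sqrt{q+d})^d}{d!}<\infty .
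\end{equation}
In particular, the series \eqref{eq:G} is entire.

\subsection{Proof of Proposition \ref{prop:void} for the network}
Let $L>x_q$. The configuration $\EG(\T_n)$ is uniform on the set of sorting networks equipped with increasing times in $(0,L)$. The volume of the part of this set that avoids $\Rg$ is
$$\tr\Bigl(e^{x_1D_{k_0}}e^{(x_2-x_1)D_{k_1}}\cdots e^{(x_q-x_{q-1})D_{k_{q-1}}}e^{(L-x_q)D_{k_q}}\Bigr).$$
Since $e^{xD_{k_{i-1}}}e^{-xD_{k_i}}=e^{x\partial_i}1$, we get
$$\pr{\EG(\T_n)\cap\Rg=\emptyset}=\phi_n\bigl((e^{x_1\partial_1}1)\cdots(e^{x_q\partial_q}1)\bigr).$$
This is the series \eqref{eq:G} with $\phi_n$ in place of $\phi$. It converges to $G(\Rg)$ by Lemma \ref{lem:phi}(a), \eqref{eq:dom}, \eqref{eq:sum} and dominated convergence. \qed

\subsection{The particle system samples reduced words}
For a finite set $P\subset\N$, let $u_P^\uparrow$ and $u_P^\downarrow$ be the products of the $u_k$, $k\in P$, in increasing and in decreasing order.

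Consider a site at time $j$. Let $P$ and $Q$ be the sets of rows of the particles that arrive from the left and from the right. We count the new particle of row $j$ in one of these two sets, by a fair coin that has no effect on the dynamics. Let $Q'$ and $P'$ be the sets of rows of the particles that leave to the left and to the right.

Split $P\cup Q$ into maximal \emph{runs} of consecutive integers. Definition \ref{def:system} then reads as follows. The bottom element of each run goes into one of $P',Q'$ by a fair coin. Any other element $k$ of the run belongs to $P'$ if and only if $k-1\in P$, and to $Q'$ if and only if $k-1\in Q$.

Call an input $(P,Q)$ \emph{admissible} if no run has its top element in $P\cap Q$. Call an output $(Q',P')$ admissible if no run of $P'\cup Q'$ has its bottom element in $P'\cap Q'$. For inadmissible pairs, the words $u_P^\uparrow u_Q^\downarrow$ and $u_{Q'}^\downarrow u_{P'}^\uparrow$ vanish.

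\begin{lemma}\label{lem:vertex}
The rule above is a doubly stochastic matrix from admissible inputs to admissible outputs, both formed by subsets of $[1,j]$. It always satisfies $u_P^\uparrow u_Q^\downarrow=u_{Q'}^\downarrow u_{P'}^\uparrow$.
\end{lemma}
\begin{proof}
An admissible output with $c$ runs determines the input, except for the side of the top element of each run. So it comes from exactly $2^c$ admissible inputs, with probability $2^{-c}$ from each.

Letters from different runs commute, so it suffices to prove the identity for one run $[a,b]$. We use induction on $b-a$, the case $a=b$ being trivial. By induction, the letters larger than $a$ in $u_P^\uparrow u_Q^\downarrow$ can be rewritten as $Xu_{a+1}X'$, where $X$ and $X'$ are the required words in the letters larger than $a+1$. These commute with $u_a$. It remains to note that
$$u_a^{\gamma}\,u_{a+1}\,u_a^{\delta}=u_{a+1}^{\delta}\,u_a\,u_{a+1}^{\gamma}\qquad\text{for }(\gamma,\delta)\in\{(1,0),(0,1),(1,1)\}.\qedhere$$
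\end{proof}

Join each site $(x,j)$ to $(x\pm1,j+1)$ by an edge, and label each edge by the set of rows of the particles that traverse it. We also include edges arriving at time $1$, with empty labels. Let $n$ be odd, and consider the triangle of the $N$ sites $(x,j)$ with $|x|\le n-1-j$. Its apex is $(0,n-1)$. For even $n$ everything below holds for a shifted triangle.

We process the sites of the triangle one at a time, each after the two sites below it. The \emph{cut} initially consists of the $2(n-1)$ edges arriving at the bottom sites. Processing a site replaces its two incoming edges by its two outgoing edges. Thus the cut always has one edge over each half-integer of $(1-n,n-1)$.

A \emph{configuration} consists of two kinds of data. First, each edge of the cut that starts at time $j$ gets a label, which is an arbitrary subset of $[1,j]$. Second, each unprocessed site gets one of three states: no new particle, a new particle counted in $P$, or a new particle counted in $Q$.

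The \emph{word} of a configuration is read from left to right. An edge directed to the right with label $P$ contributes $u_P^\uparrow$. An edge directed to the left with label $Q$ contributes $u_Q^\downarrow$. At an integer $x$ we write $u_j$ for each unprocessed site $(x,j)$ with a new particle; these letters commute, since the values of $j$ have the same parity. The sum of the words of all configurations is a product of factors $B^{(j)}$ and $A^{(j)}$ for the edges and $1+2u_j$ for the unprocessed sites.

\begin{lemma}\label{lem:cut}
At every stage there are exactly $2^N$ configurations with word $u_{w_0}$. The configuration produced by the particle system is uniformly distributed among them.
\end{lemma}
\begin{proof}
At the start all labels are empty. A word of length $N$ then requires a new particle at each of the $N$ sites. In that case the word is $(u_1)(u_2u_1)\cdots(u_{n-1}\cdots u_1)=u_{w_0}$, up to commutations. This proves the claim for the initial cut.

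When $(x,j)$ is processed, the other unprocessed sites above $x$ carry letters at least $j+2$, which commute with all letters involved in the step. By Lemma \ref{lem:vertex}, the step preserves the word and acts as a doubly stochastic matrix between the two sets of configurations with word $u_{w_0}$.
\end{proof}

The final cut gives the product $A^{(1)}\cdots A^{(n-1)}B^{(n-1)}\cdots B^{(1)}$. For every $Y$,
\begin{equation}\label{eq:fold}
\tr\bigl(A^{(1)}\cdots A^{(n-1)}\,Y\,B^{(n-1)}\cdots B^{(1)}\bigr)=\tr(YB^n)=2^N\widetilde\phi_n(Y).
\end{equation}
Indeed, by \eqref{eq:cyc} the left side equals $\tr\bigl(YB^{(n-1)}\cdots B^{(1)}B_{n-1}\cdots B_1\bigr)$. Write the $n$ factors of $B^n$ as $B^{(j)}B_{j+1}$ for $j=n-1,\dots,0$. Since $B_{j+1}$ commutes with $B^{(j')}$ for $j'<j$, the first equality follows. The case $Y=1$ and Lemma \ref{lem:cut} give $\tr B^n=2^N$.

\begin{lemma}\label{lem:density}
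Fix $k$. As $m\to\infty$, the probability that a site at time $m$ is occupied in row $k$ is at most $(\phi(u_k)+o(1))/\sqrt m$.
\end{lemma}
\begin{proof}
Take $n=m$, and consider the edge leaving the apex to the right. It corresponds to the factor $B^{(n-1)}=B$ of the final cut. The terms of $B$ that contain $u_k$ add up to $YB$, where $Y=B^{(k-1)}u_k(B^{(k)})^{-1}$. This $Y$ is $u_k$ plus a fixed combination of longer words. By Lemma \ref{lem:cut}, \eqref{eq:fold} and Lemma \ref{lem:phi}(a), the label of the edge contains $k$ with probability
$$\widetilde\phi_m(Y)=\frac{\phi(u_k)+o(1)}{2\sqrt m}.$$
A site has two incoming edges, and the system is invariant under reflection and under even shifts.
\end{proof}

\subsection{Proof of Proposition \ref{prop:void} for the particle system}
Let $m$ be large. Choose $r=O(\sqrt m)$ with $r>2\sqrt m\,x_q+2$ such that $n=m+r$ is odd. The triangle has $r$ sites at time $m$, at positions $1-r,3-r,\dots,r-1$. Let $\nu_i$ be the number of those with position at most $2\sqrt m\,x_i$. Then
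\begin{equation}\label{eq:nu}
\frac{2\nu_i-r}{2\sqrt m}\to x_i .
\end{equation}

\textbf{Step 1.} Process all sites at times less than $m$. The product along the cut is
$$A^{(1)}\cdots A^{(m-1)}\;\Pi\;B^{(m-1)}\cdots B^{(1)}.$$
Here $\Pi$ consists of $r$ pairs $B^{(m-1)},A^{(m-1)}$, one pair for the two edges entering each site at time $m$, interspersed with the factors $1+2u_j$, $j\ge m$, of the unprocessed sites.

The event $\Xi_m\cap\Rg=\emptyset$ says that, for each $i$, the labels in the pairs numbered $\nu_i+1,\dots,\nu_{i+1}$ contain no letters smaller than $k_i$. So we give the factors of these pairs the subscript $k_i$. By Lemma \ref{lem:cut}, the probability of the event is $2^{-N}$ times $\tr$ of the resulting product.

\textbf{Step 2.} For $i=1,\dots,q$, insert a \emph{marker} $Y_i=1$ after the first $\nu_i$ pairs. The subscript is $k_{i-1}$ immediately to the left of $Y_i$, and $k_i$ immediately to its right. We now transform the product by \eqref{eq:YB} and \eqref{eq:cross}. In the process each $Y_i$ will remain of the form $f(\partial_i)1$, with $f$ a polynomial of degree at most $r$.

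By Lemma \ref{lem:theta}(b), the markers then involve only letters up to $q+r\le m-2$. This has two consequences. They commute with the factors $1+2u_j$, $j\ge m$. And \eqref{eq:cross} holds with any superscript $j\ge m-1$ on $A$ and $B$, as we see by applying it in the algebra generated by $u_1,\dots,u_j$.

Process the remaining sites. Before processing a site, move the factor $B$ of its left incoming edge to the right, through any markers that separate it from the factor $A$ of its right incoming edge. The two factors now have the same subscript, and we exchange them by \eqref{eq:YB}. When all sites are processed, every $A$ is to the left of every $B$. Then move each $A$ to the left, and each $B$ to the right, through all remaining markers.

Regard the factors produced by \eqref{eq:YB} as continuations of the old ones. The factors $A$ cross markers only leftward, and the factors $B$ only rightward. Hence $Y_i$ is crossed exactly once by each of the $\nu_i$ factors $B$ of $\Pi$ that started on its left, and once by each of the $r-\nu_i$ factors $A$ of $\Pi$ that started on its right. At the end all factors have subscript $k_0=k_q=1$. By \eqref{eq:cross} and \eqref{eq:fold}, we obtain the exact formula
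\begin{equation}\label{eq:exact}
\pr{\Xi_m\cap\Rg=\emptyset}=\widetilde\phi_n(Y_1\cdots Y_q),\qquad Y_i=(1+\partial_i)^{\nu_i}(1-\partial_i)^{r-\nu_i}\,1 .
\end{equation}

\textbf{Step 3.} Write $(1+z)^{\nu_i}(1-z)^{r-\nu_i}=\sum_je_{i,j}z^j$, so that $Y_i=\sum_je_{i,j}\theta_{i,j}$. We have $|e_{i,j}|\le r^j/j!$. Since $r=O(\sqrt m)$ and $n\sim m$, relation \eqref{eq:nu} gives
$$\Bigl(1+\frac z{2\sqrt n}\Bigr)^{\nu_i}\Bigl(1-\frac z{2\sqrt n}\Bigr)^{r-\nu_i}\to e^{x_iz}$$
locally uniformly in $z\in\mathbb C$. Hence $(2\sqrt n)^{-j}e_{i,j}\to x_i^j/j!$.

By Lemma \ref{lem:phi}(a), the expansion of \eqref{eq:exact} converges to \eqref{eq:G} term by term. All letters in it are at most $q+r\le n/2$. So \eqref{eq:dom} applies to $n^{d/2}\widetilde\phi_n$, and the terms are dominated by those of \eqref{eq:sum} with $X=\sup_m r/\sqrt n$. This completes the proof. \qed

\section{Proofs of the main theorems}

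\begin{proof}[Proof of Theorem \ref{thm:edge}]
Part (a) follows from Proposition \ref{prop:local}, applied to all integers $K,\tau$ and to the restrictions of $\T$.

For (b), use Theorem \ref{thm:GX} and Skorokhod's representation theorem to make $\T_n\to\T$ entrywise almost surely. Fix $K$ and $\tau$, and take $R$ and $O$ from Proposition \ref{prop:local}. For large $n$ we have $\T_n|_{\Delta_R}\in O$, so $\EG(\T_n)$ coincides with $\EG(\T_n|_{\Delta_R})$ in $[1,K]\times(0,\tau]$. For large $n$, the entries of $\T_n|_{\Delta_R}$ are also in the same relative order as those of $\T|_{\Delta_R}$. Corresponding entries are then recorded in the same rows. Hence $\EG(\T_n)\to\EG(\T)$ vaguely on $\N\times(0,\infty)$.

By \eqref{eq:depois}, the restriction of $\Sw_n$ to positive times has the same limit in distribution. The law of $\Sw_n$ is invariant under time shifts by $2n^{-3/2}\Z$. So the sequence $\Sw_n$ is tight, and every limit point is stationary. Such a limit point is determined by its restriction to positive times.
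\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walks}]
The rescaled sites have spacing $1/\sqrt m$. By Lemma \ref{lem:density}, the sequence $\Xi_m$ is tight, and any limit point $\Xi$ has intensity at most $\phi(u_k)\,dx$ in row $k$. The process $\Xi$ is stationary, because $\Xi_m$ is invariant under shifts by $\Z/\sqrt m$. Stationary processes have no points at fixed times, so void probabilities pass to the limit. Proposition \ref{prop:void} gives
\begin{equation}\label{eq:same}
\pr{\Xi\cap\Rg=\emptyset}=G(\Rg)=\pr{\Sw\cap\Rg=\emptyset}\qquad\text{for all regions }\Rg .
\end{equation}

Let $\Xi^K$ and $\Sw^K$ be the projections of the first $K$ rows to $\R$, counted with multiplicity. The process $\Sw^K$ is simple, since the entries of $\T$ are distinct. We check that $\Xi^K$ is simple too. The linear terms of \eqref{eq:G} give
$$1-G\bigl([1,K]\times(0,x]\bigr)=x\sum_{k\le K}\phi(u_k)+O(x^2).$$
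Subdivide $(0,1]$ into equal intervals whose length tends to $0$. We find that the mean number of \emph{distinct} points of $\Xi^K$ in $(0,1]$ is $\sum_{k\le K}\phi(u_k)$. This is also our upper bound on the mean number counted with multiplicity. So $\Xi^K$ is simple.

Thus $\bigcup_K\{K\}\times\Xi^K$ and $\bigcup_K\{K\}\times\Sw^K$ are simple point processes on $\N\times\R$. By \eqref{eq:same} and stationarity, they have the same void probabilities on finite unions of sets $\{K\}\times(x,y]$. These probabilities determine the law of a simple point process \cite[Chapter 2]{K}. Row $K$ of $\Xi$ is the difference $\Xi^K-\Xi^{K-1}$, and likewise for $\Sw$. Hence $\Xi$ and $\Sw$ have the same law.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:row1}]
By Theorems \ref{thm:edge} and \ref{thm:walks}, the limit in \eqref{eq:pf} equals the limit of the same void probability for row $1$ of $\Xi_m$. This row is a system of coalescing simple random walks started from every site.

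We use the standard duality. Attach a coin to every site. The coins also define coalescing simple random walks that run backward in time on the odd sublattice and do not cross the forward walks. An interval between two odd points is empty at time $m$ if and only if the backward walks from its endpoints have merged by time $1$.

By the invariance principle, the limit is therefore the probability that standard coalescing Brownian motions started from $x_1,\dots,x_{2q}$ have merged by time $1/4$ in the pairs $(1,2),\dots,(2q-1,2q)$. Equivalently, the corresponding annihilating system is extinct at that time. By \cite[Section 2.3]{TZ}, this is the void probability of coalescing Brownian motions started from every point, and these probabilities characterize their law at a fixed time.

By \cite[Theorem 3]{TZ} with $g=0$, the extinction probability is the Pfaffian of the two-particle extinction probabilities. By the reflection principle, two standard Brownian motions at distance $x$ meet by time $1/4$ with probability $\erfc(x)$.
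\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meso}]
Take $L=2\sqrt{k_n(n-k_n)}$, and consider the point process
$$\mathcal X_n=\bigl\{(a+b-2k_n,\ \T_n(a,b)):\ [a,b]\in\Delta_n\bigr\}.$$

\textbf{Step 1.} We show that the correlation functions of $\mathcal X_n$ converge to limits that do not depend on the sequence $k_n$.

Encode an ideal $\mu\subset\Delta_n$ by the positions $2a+\alpha_a$, $1\le a\le n-1$. They form an $(n-1)$-element subset of $[2,2n-1]$, that is, a basis vector $\langle\mu|$ of an exterior power. Let $E_{l,l'}$ be the action of the matrix unit that moves a point from $l$ to $l'$. Then $E_{l,l+1}$ adds a box of level $l$ when this is possible, and gives $0$ otherwise. Put $V=\sum_lE_{l,l+1}$.

For $t_1<\dots<t_q<L$, the joint density of entries $t_1,\dots,t_q$ on levels $l_1,\dots,l_q$ is
$$\frac{\bigl\langle\emptyset\bigr|\prod_{i=1}^q\bigl(e^{t_iV}E_{l_i,l_i+1}e^{-t_iV}\bigr)\,e^{LV}\bigl|\Delta_n\bigr\rangle}{\langle\emptyset|e^{LV}|\Delta_n\rangle}.$$
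We evaluate it by the identities
$$e^{tV}E_{l,l+1}e^{-tV}=\sum_{i,j\ge0}\frac{t^i(-t)^j}{i!\,j!}E_{l-i,l+1+j},\qquad \frac{\langle\mu|e^{LV}|\Delta_n\rangle}{\langle\emptyset|e^{LV}|\Delta_n\rangle}=L^{-|\mu|}w_n(\mu).$$
Up to sign, $E_{l-i,l+1+j}$ either gives $0$ or adds one box on each of the levels $l-i,\dots,l+j$. So the density is a linear combination of the numbers $L^{-|\mu|}w_n(\mu)$. The absolute values of the coefficients with $|\mu|=q+d$ add up to at most $(2qt_q)^d/d!$.

Each ideal that occurs has at most $q$ boxes on each level, so its boxes have at most $2q$ elements. Keep the differences $l_i-2k_n$ fixed. Then these boxes lie within distance $d+C$ of $k_n$. One of $k_n$ and $n-k_n$ is at least $n/2$, so they satisfy $a(n-b)\le C'(1+d)L^2$. By Lemma \ref{lem:hook}(a),
$$L^{-|\mu|}w_n(\mu)\le\bigl(C''\sqrt{1+d}\,\bigr)^{q+d}.$$
For fixed $d$ and large $n$, the shifted ideals $\mu-k_n$ and their coefficients do not depend on $n$. Lemma \ref{lem:hook}(c) and dominated convergence now prove the claim. They also show that the correlation functions are bounded on compact sets, uniformly in $n$.

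\textbf{Step 2.} For $k_n=\lfloor n/2\rfloor$, Gorin and Rahman \cite[Sections 1.2 and 1.4]{GR} proved that $\mathcal X_n$ converges to a determinantal process $\mathcal X$ with a locally bounded kernel. They also proved that almost surely, for every $\tau$, there are arbitrarily remote levels on both sides of $0$ on which $\mathcal X$ has no points in $[0,\tau]$.

By the uniform bounds of Step 1, the limits found there are the correlation functions of $\mathcal X$. By Hadamard's inequality, they determine its law. Hence $\mathcal X_n$ converges in distribution to $\mathcal X$ for every sequence $k_n$ in the theorem.

\textbf{Step 3.} The empty box changes its level by $\pm1$ at each move. So, once entries larger than $\tau$ are replaced by $\infty$, it cannot enter a level without finite entries. Between two such levels, the output up to time $\tau$ is a function of the finitely many points of $\mathcal X_n$ lying there, and the recorded rows depend only on the relative order of these points. The points of $\mathcal X$ have distinct times almost surely, so this function is almost surely continuous at $\mathcal X$.

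Thus $\EG(\T_n)$, shifted by $k_n$, has the same limit for every sequence $k_n$. By \eqref{eq:depois}, so does the process in the theorem. For $k_n=\lfloor n/2\rfloor$ this limit is $S_{\rm local}$, by \cite[Theorem 1.2]{GR}.
\end{proof}

\end{document}
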